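# Bulk and hard-edge universality for all β under a local condition at one point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the β-ensemble of a general measure μ on the real line, for arbitrary β > 0. If the tangent measure of μ at a point is Lebesgue measure, the local statistics there converge to Sine_β. If it is $x^\alpha dx$ on a half-line, they converge to the hard-edge Bessel process. For compactly supported μ nothing else is assumed, so bulk universality holds at almost every point where μ′ > 0. Such results were known only for β = 2. For varying weights $e^{-\beta nV}$ we prove fixed-energy universality for continuous potentials that are differentiable at the point in question, provided the equilibrium density is continuous and positive there.

## 1. Introduction

Fix β > 0. Let μ be a measure on ℝ with finite moments and infinite support. Its *β-ensemble* is the probability measure

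$$\frac1{Z_n}\prod_{i<j}|x_i-x_j|^\beta\prod_{j=1}^n d\mu(x_j).$$

For β = 1, 2, 4 these are the eigenvalue laws of the orthogonal, unitary and symplectic ensembles.

Kuijlaars and Vanlessen [KV] obtained the sine and Bessel kernels for β = 2 and a Jacobi weight multiplied by a positive analytic function. They were motivated by two predictions. Dyson predicted that bulk statistics depend only on the symmetry class. Nagao and Wadati predicted that at a hard edge only the local form of the weight matters. We prove both for every β > 0.

### Known results

**The case β = 2.** Lubinsky [Lu1] replaced analyticity by local continuity and Stahl–Totik regularity. Findley, Simon and Totik extended this; see the survey [Lu2]. Eichinger, Lukić and Simanek [ELS] found a purely local sufficient condition. The best result is due to Eichinger, Lukić and Woracek [ELW]. For a determinate μ, they show that the Christoffel–Darboux kernel has a sine or Bessel limit, with regularly varying scaling, if and only if μ has the corresponding tangent measure. Non-smooth varying weights were treated by Levin and Lubinsky [LL]. All these proofs use the reproducing kernel, which describes the ensemble only when β = 2.

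**The case β ≠ 2.** To my knowledge, all previous results require smooth weights.

- Bourgade, Erdős and Yau [BEY] proved bulk universality, averaged in the energy, for $C^4$ potentials with a regular one-cut equilibrium measure. Landon, Sosoe and Yau [LSY] obtained fixed energy for β ≥ 1.
- Shcherbina [Sh] treated analytic multi-cut potentials. Other approaches for smooth one-cut potentials are in [BFG, BH].
- The hard-edge limit is known for the Laguerre and Jacobi ensembles [RR, HM], and for Laguerre-type polynomial potentials when β = 1, 4 [DGKV]. Rider and Waters [RW] proved it for β ≥ 1 and polynomial $V$ with $V(x^2)$ uniformly convex.

### New results

We treat two cases together.

| case | $p$ | $\alpha$ | $d\nu$ | limit $\Xi$ |
|---|---|---|---|---|
| bulk | 1 | $0$ | $dx$ on ℝ | $\mathrm{Sine}_\beta$ |
| hard edge | 2 | $>-1$ | $x^\alpha dx$ on $(0,\infty)$ | $\mathrm{Bessel}_{\beta,\alpha}$ |

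Here $\mathrm{Sine}_\beta$ is the scaling limit at 0 for the measure $e^{-\beta x^2/4}dx$ [VV], dilated to have intensity one. The process $\mathrm{Bessel}_{\beta,\alpha}$ is the scaling limit at 0 for $x^\alpha e^{-\beta x/2}dx$ on $(0,\infty)$ [RR], dilated so that its $k$th point is asymptotic to $k^2$. (Our proof shows that this normalization is possible.) We use [VV] and [RR] only to identify our limits. Point processes converge in law for the vague topology.

For $\xi\in\operatorname{supp}\mu$ put $\mu_r(A)=\mu(\xi+rA)/\mu([\xi-r,\xi+r])$. Our local condition is

$$\mu_r\to c\,\nu\quad\text{vaguely as } r\downarrow0,\text{ for some }c>0. \tag{T}$$

**Theorem 1.** *Let β > 0. Suppose that polynomials are dense in $L^\beta(\mu)$ and that (T) holds at ξ. For $n\ge2$ define $r_n>0$ by*

$$\mathbb E\sum_{j=1}^n\frac{r_n^2}{r_n^2+(x_j-\xi)^2}=1 .$$

*Then $r_n\to0$ and $\{(x_j-\xi)/(\lambda r_n)\}_{j\le n}\to\Xi$. The constant $\lambda>0$ is determined by $\mathbb E\sum_{x\in\Xi}(1+\lambda^2x^2)^{-1}=1$. In the bulk $\lambda=\pi$.*

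The density hypothesis is automatic if μ has compact support or an exponential moment. For β = 2 it follows from determinacy, and (T) is the condition shown to be sharp in [ELW]. The measure may be singular, or even pure point. Lebesgue's differentiation theorem gives the following.

**Corollary.** *For every compactly supported μ and every β > 0, the local statistics converge to $\mathrm{Sine}_\beta$ at Lebesgue-almost every ξ with $\mu'(\xi)>0$.*

The second theorem allows varying weights and gives the scale explicitly. Let $J$ be a closed interval, possibly unbounded. Let $V:J\to\mathbb R$ be continuous, with $V(x)/\log|x|\to+\infty$ at infinity. Let $w>0$ a.e. on $J$, with $\int_J w(x)(1+|x|)^{-d}dx<\infty$ for some $d$. Let σ be the equilibrium measure, that is, the probability measure on $J$ minimizing $\iint\log|x-y|^{-1}d\sigma d\sigma+2\int V d\sigma$.

**Theorem 2.** *Let β > 0. Let ξ be an interior point of $J$ (bulk) or its left endpoint (hard edge). Suppose that $V$ is differentiable at ξ and that σ is absolutely continuous near ξ. Suppose also that, as $x\to\xi$ in $J$,*

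$$w(x)\sim c|x-\xi|^\alpha,\qquad \sigma'(x)\sim\frac{\varrho}{p}|x-\xi|^{1/p-1},\qquad c,\varrho>0 .$$

*Then the β-ensemble of $e^{-\beta nV}w\,dx$ satisfies $\{(n\varrho)^p(x_j-\xi)\}_{j\le n}\to\Xi$.*

There is no assumption on the number of cuts or on the behaviour of σ elsewhere.

Taking $V=0$ and $J=[-1,1]$ returns to the setting of [KV]. Let $w=(1-x)^\alpha(1+x)^{\alpha'}h$ be integrable, with $h>0$ a.e. If $h$ is continuous and positive at $\xi\in(-1,1)$, respectively at 1, then for every β > 0

$$\Big\{\frac{n(x_j-\xi)}{\pi\sqrt{1-\xi^2}}\Big\}\to\mathrm{Sine}_\beta,\qquad\text{respectively}\qquad \Big\{\frac{2n^2(1-x_j)}{\pi^2}\Big\}\to\mathrm{Bessel}_{\beta,\alpha}.$$

The proofs also give convergence of the normalized characteristic polynomial and of all moments of continuous compactly supported linear statistics (Proposition 5). We do not obtain rates. Nor do we extend to β ≠ 2 the converse in [ELW] or its results on jumps and interior power singularities.

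### Method and credits

We start from an identity for random Lagrange polynomials due to Ameur [Am]; see also [AMR]. The main new step is to interpolate one sample of the characteristic polynomial at the zeros of another. This shows that microscopic limits are entire functions of deterministic exponential type with rigid zeros. No local law is needed as input. The use of normal families follows Lubinsky's work for β = 2.

The limiting zeros satisfy Dobrushin–Lanford–Ruelle (DLR) equations, established for $\mathrm{Sine}_\beta$ in [DHLM]. Uniqueness of *stationary* bulk solutions, under energy or variance assumptions, was proved by Assiotis [As], and by Chabredier and Leblé [CL] using [EHL]. Our limits are not known in advance to be stationary, and we also need the hard edge. Section 4 therefore proves the required uniqueness directly.

## 2. Four lemmas

Write $\langle z\rangle=(1+|z|^2)^{1/2}$. Constants $c,C>0$ may change from line to line.

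Fix $a\in\mathbb R$; in Theorem 1, $a=0$. Let $\mathcal P_n=\{e^{-az}q(z):\deg q\le n\}$. Given a measure $m$, put

$$\|Q\|^\beta=\int|Q(x)|^\beta\langle x\rangle^{-\beta-2}dm(x).$$

Let $X=\{x_1,\dots,x_n\}$ be the β-ensemble of $e^{-\beta ax}dm$. Define

$$P(z)=c_X\,e^{-az}\prod_j(z-x_j),\qquad S=\sum_j\langle x_j\rangle^{-2},\qquad N(R)=\#(X\cap[-R,R]),$$

where $c_X>0$ is chosen so that $\|P\|=1$.

If $Q\in\mathcal P_n$ has only real zeros, then $|Q(x+iy)|$ is a nondecreasing function of $|y|$. The same holds for limits of such functions. We call this property *vertical monotonicity*.

**Lemma 1 (exchange).** *For measurable $f\ge0$,*

$$\mathbb E\sum_j\frac{f(x_j,X\setminus x_j)}{\langle x_j\rangle^\beta|P'(x_j)|^\beta}\le\mathbb E\sum_j\langle x_j\rangle^{-2}\int f(t,X\setminus x_j)\,dm(t).$$

*If $f$ depends only on its first argument, the right side equals $\mathbb ES\cdot\int f\,dm$.*

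*Proof.* Let $\ell_j(y)=P(y)/(P'(x_j)(y-x_j))$. Replacing $x_j$ by $y$ multiplies the density of the ensemble with respect to $m^{\otimes n}$ by $|\ell_j(y)|^\beta$. Interchanging the variables $x_j$ and $y$ gives

$$\mathbb E\Big[f(x_j,X\setminus x_j)\int|\ell_j(y)|^\beta\langle y\rangle^{-2}dm(y)\Big]\le\mathbb E\Big[\langle x_j\rangle^{-2}\int f(t,X\setminus x_j)\,dm(t)\Big].$$

This is an inequality because, when $m$ has atoms, the left side omits configurations of zero density. Since $|y-x_j|\le\langle y\rangle\langle x_j\rangle$ and $\|P\|=1$, the integral on the left is at least $(\langle x_j\rangle|P'(x_j)|)^{-\beta}$. ∎

**Lemma 2 (interpolation).** *Let $Q\in\mathcal P_n$ and $k\ge1$, or $Q\in\mathcal P_{n-1}$ and $k=0$. Suppose that $c_j=Q(x_j)/P'(x_j)$ satisfies $|c_j|\le\Lambda\langle x_j\rangle^{k-1}$ for all $j$. Then $Q/P=T+\mathcal R$, where $T$ is a polynomial of degree less than $k$ (so $T=0$ if $k=0$), and*

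$$\mathcal R(z)=\sum_j\Big(\frac{z-i}{x_j-i}\Big)^k\frac{c_j}{z-x_j},\qquad |\mathcal R(z)|\le\Lambda S\,|z-i|^k\Big(1+\frac{\langle z\rangle}{\operatorname{dist}(z,X)}\Big).$$

*Proof.* We have $Q/P=\text{const}+\sum c_j/(z-x_j)$, and the constant vanishes if $Q\in\mathcal P_{n-1}$. Each term differs from the corresponding term of $\mathcal R$ by a polynomial of degree less than $k$. The bound follows term by term from $\langle x_j\rangle\le\langle z\rangle+|z-x_j|$. ∎

**Lemma 3 (a lower bound gives an upper bound).** *Let $F$ be entire and vertically monotone. Suppose $|F(z^p)|\ge c\langle z\rangle^{-k}$ for $\operatorname{Im}z\ge1$. Then $|F(\zeta)|\le C\exp(C|\zeta|^{1/p})$ on ℂ, where $C$ depends only on $c$, $k$ and an upper bound for $|F((2i)^p)|$.*

*Proof.* The function $v(z)=\log|F(z^p)|+k\log|z+i|-\log c$ is nonnegative and harmonic in $\operatorname{Im}z>1$. Harnack's inequality gives $v(z)\le C|z|v(2i)$ when $\operatorname{Im}z\ge\max(2,|z|/3)$. For any ζ, the point $\operatorname{Re}\zeta+i(|\zeta|+36)$ equals $z^p$ for such a $z$. Apply vertical monotonicity. ∎

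Let $\mathsf P[\cdot]$ denote the Poisson integral in the upper half-plane, and put

$$\omega(t)=|t|^{p(\alpha+1)-1}\langle t\rangle^{-p(\beta+2)}.$$

**Lemma 4.** *If $A\subset\mathbb R$ and $\int_Ae^{\beta v}\omega\,dt\le C$, then $\mathsf P[v^+1_A](z)\le C'\log(2+|z|)$ for $\operatorname{Im}z\ge1$.*

*Proof.* We have $\beta v^+\le e^{\beta v}\omega+C\log^+(1/|t|)+C\log\langle t\rangle$. The Poisson kernel is at most 1, and $\mathsf P[\log\langle\cdot\rangle](z)=\log|z+i|$. ∎

## 3. Microscopic limits are Gibbs states

Infinite products and sums over a configuration are understood as limits over $|y|\le T$ as $T\to\infty$. We label points increasingly. In the bulk the labels are $k\in\mathbb Z$, with $x_{-1}<0\le x_0$. At the hard edge they are $k\ge1$.

**Definition.** A simple point process $X\subset\operatorname{supp}\nu$ is a *Gibbs state* if the following hold.

- **(G1)** $|x_k^{1/p}-k|\le L\langle k\rangle^{1/8}$ for all $k$, where the random variable $L\ge1$ has all moments finite.
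- **(G2)** Let $I=[-R,R]$, with $R>0$ arbitrary. Given $X\setminus I$ and $N(R)$, the points in $I$ have law proportional to
$$\prod_{i<j}|u_i-u_j|^\beta\prod_i\Big(\prod_{y\in X\setminus I}|1-u_i/y|^\beta\Big)1_I(u_i)\,d\nu(u_i).$$
- **(G3)** In the bulk, the sum of $|x-y|^{-1}$ over distinct $x,y\in X\cap[-2,2]$ has a finite moment of some order greater than 1.

Let $m_n$ be a sequence of measures, with associated objects $\|\cdot\|_n,X_n,P_n,S_n,N_n$. The index $n$ may run along a subsequence. Consider three hypotheses, with constants independent of $n$.

- **(A)** $m_n\to c\nu$ vaguely, and $m_n([-R,R])\le e^{CR}$ for $R\ge1$.
- **(B)** $|Q(z)|\le Ce^{C|z|}\|Q\|_n$ on ℂ, for all $Q\in\mathcal P_n$ with only real zeros.
- **(C)** There are $H_n\in\mathcal P_n$ converging locally uniformly to a function $H$, and numbers $d,\tau_0\ge0$, such that
$$\sup_n\int|H_n|^\beta\langle x\rangle^{-d}dm_n<\infty,\qquad |H(z^p)|\ge c\langle z\rangle^{-C}e^{\tau_0\operatorname{Im}z}\quad(\operatorname{Im}z\ge1).$$

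**Proposition 5.**

(i) *Under (A) and (B), the pairs $(P_n,X_n)$ are tight, with locally uniform convergence in the first component. Every moment of $\sup_{R\ge1}N_n(R)/R$ is bounded in $n$.*

(ii) *Assume also (C), and let $(P_n,X_n)\to(F,X)$ in law. Suppose that $\mathbb P(X\neq\emptyset)>0$ or that $H$ has infinitely many zeros. Then there is a constant $\tau>0$, with $\tau\ge\tau_0$, such that $(\tau/\pi)^pX$ is a Gibbs state. Almost surely,*

$$F(z)=F(0)\prod_{x\in X}(1-z/x),\qquad \lim_{y\to\infty}y^{-1}\log|F((iy)^p)|=\tau. \tag{3.1}$$

*Proof.* **Step 1: counting points.** Let $R\ge1$ and $x_j\in[-R,R]$. Apply Jensen's formula to $P_n(z)/(z-x_j)$ on the circle $|z-x_j|=2eR$. By (B), this gives $N_n(R)\le CR-\log|P_n'(x_j)|$. Lemma 1 and (A) then yield

$$\mathbb Ee^{\beta N_n(R)}\le1+e^{CR}\,\mathbb E\sum_{|x_j|\le R}|P_n'(x_j)|^{-\beta}\le e^{C'R}(1+\mathbb ES_n).$$

Since $S_n\le C\sum_{l\ge0}4^{-l}N_n(2^l)$, we get $\mathbb ES_n\le C+C\log(1+\mathbb ES_n)$. Hence $\mathbb ES_n\le C$, and so $\mathbb P(N_n(R)>tR)\le e^{(C-\beta t)R}$. Summing over dyadic $R$ gives the moment bounds. Tightness of $P_n$ follows from (B) and Montel's theorem. This proves (i).

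**Step 2: first properties of the limit.** By Skorokhod's theorem we may assume that $(P_n,X_n)\to(F,X)$ almost surely. For a compact interval $A\subset[-R,R]$, Lemma 1 gives

$$\mathbb E\sum_{x_j\in A}|P_n'(x_j)|^{-\beta}\le C_R\,m_n(A).$$

Since $|P_n'|\le C_R$ on $A$, the intensity of $X$ is locally bounded by a multiple of ν. Thus $X\subset\operatorname{supp}\nu$, and $X$ almost surely avoids any given point. In particular,

$$\operatorname{dist}(z^p,X)\ge1\quad\text{whenever }\operatorname{Im}z\ge1 .$$

By Fatou's lemma, the same estimate shows that $F'(x)\ne0$ for every $x\in X$. So $X\neq\emptyset$ implies $F\not\equiv0$. Whenever $F\not\equiv0$, Hurwitz's theorem shows that $X$ is its zero set, and the zeros are simple.

Put $\tilde F(z)=F(z^p)$. Since $\|P_n\|_n=1$, we have $\int_{\mathbb R}|\tilde F|^\beta\omega\,dt\le C$ with a deterministic $C$.

**Step 3: exponential type.** In this step we work on the event $F\not\equiv0$. Fix an integer $k\ge2+d/\beta$. Lemma 1 with $f=|H_n|^\beta\langle x\rangle^{-d}$ shows that Lemma 2 applies to $Q=H_n$, with a random $\Lambda_n$ satisfying $\mathbb E\Lambda_n^\beta\le C$.

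By Fatou's lemma, $\Lambda_nS_n$ is almost surely bounded along some subsequence. Along it the polynomials $T$ of Lemma 2 stay bounded, because $H_n/P_n$ converges in the upper half-plane. Hence $|H/F|(\zeta)\le C\langle\zeta\rangle^{k+1}$ when $\operatorname{dist}(\zeta,X)\ge1$, with a random $C$. So $|\tilde F(z)|\ge c\langle z\rangle^{-C}e^{\tau_0\operatorname{Im}z}$ for $\operatorname{Im}z\ge1$, with random constants.

By Lemma 3, $\tilde F$ has exponential type. By Lemma 4, $\int\log^+|\tilde F(t)|\langle t\rangle^{-2}dt<\infty$. Thus $\tilde F$ is in the Cartwright class. It is real on ℝ, and its zeros are real and nonzero. Such a function, of type τ, satisfies

$$\tilde F(z)=\tilde F(0)\prod_{\tilde F(t)=0}(1-z/t),\qquad \log|\tilde F(z)|=\tau\operatorname{Im}z+\mathsf P[\log|\tilde F|](z)\quad(\operatorname{Im}z>0);$$

see [Le, Lectures 16–17]. Use Lemma 4 for the upper bound, and the Poisson formula in $\operatorname{Im}z>1$ for the lower bound. We obtain

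$$c'\langle z\rangle^{-C'}\le|\tilde F(z)|e^{-\tau\operatorname{Im}z}\le C\langle z\rangle^{C}\qquad(\operatorname{Im}z\ge1). \tag{3.2}$$

Here $C$ is deterministic, while $c'$, $C'$ and $\tau\ge\tau_0$ are so far random. This gives (3.1) with a random τ. If $\tau=0$, then (3.2) and vertical monotonicity show that $F$ is a polynomial.

**Step 4: the DLR equations.** Fix $I=[-R,R]$ and put $G_n=P_n/\prod_{x_j\in I}(z-x_j)$. The law of $X_n$ is invariant under resampling the points in $I$ from the law proportional to

$$\prod_{i<j}|u_i-u_j|^\beta\prod_i|G_n(u_i)|^\beta1_I(u_i)\,dm_n(u_i).$$

Almost surely $N_n(R)$ is eventually constant. If that constant is nonzero, then $F\not\equiv0$. By (3.1), $G_n$ then converges uniformly on $I$ to a nonzero multiple of $\prod_{y\in X\setminus I}(1-z/y)$. Also $m_n|_I\to c\nu|_I$ weakly.

So the resampling kernels converge almost surely to the kernel in (G2), which therefore preserves the law of $X$. That kernel depends only on $(X\setminus I,N(R))$ and leaves this pair unchanged. Hence it is the conditional law, and (G2) holds.

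For $M\ge1$ and $R>R_0$, (G2) and scaling give

$$\mathbb P(\#X=M,\ X\subset[-R_0,R_0])\le(R_0/R)^{(\alpha+1)M+\beta M(M-1)/2}.$$

Let $R\to\infty$. It follows that, almost surely, either $X$ is empty, or $X$ is infinite and $\tau>0$.

**Step 5: the type is deterministic.** Let $Q_n\to G$ be any deterministic sequence satisfying (C), with $\tau_1$ in place of $\tau_0$, such that $G$ has infinitely many zeros. Divide $Q_n$ by a fixed, sufficiently large number of linear factors, corresponding to zeros that converge to zeros of $G$. After this division we have

$$Q_n\in\mathcal P_{n-1},\qquad\sup_n\int|Q_n|^\beta\langle x\rangle^{2\beta}dm_n<\infty,$$

and the lower bound on $G$ keeps its form.

By Lemma 1, $|Q_n(x_j)/P_n'(x_j)|\le\Lambda_n\langle x_j\rangle^{-1}$ with $\mathbb E\Lambda_n^\beta\le C$. Lemma 2 with $k=0$ gives, almost surely,

$$|G(\zeta)|\le2\Lambda\langle\zeta\rangle|F(\zeta)|\qquad\text{if }\operatorname{dist}(\zeta,X)\ge1, \tag{3.3}$$

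where $\Lambda=\liminf\Lambda_nS_n$ satisfies $\mathbb E\Lambda^{\beta/2}<\infty$. If $X$ were empty, $F$ would be constant and (3.3) would force $G$ to be a polynomial. So almost surely $X\ne\emptyset$, and (3.3) gives $\tau\ge\tau_1$.

If $H$ has infinitely many zeros, we can take $Q_n=H_n$. So $\mathbb P(X\neq\emptyset)>0$ under either assumption of (ii).

Now freeze a typical realization of the whole sequence $(P_n)$ for which $X\ne\emptyset$, and use it as $(Q_n)$. This is allowed by Step 4, by (3.2), and because $\|P_n\|_n=1$. Its exponent $\tau_1$ is the value of τ for that realization. We conclude that $X\neq\emptyset$ almost surely, and that almost every value of τ is at most $\operatorname{ess\,inf}\tau$. Hence τ is a positive constant.

Put $u(z)=\log|\tilde F(z)|-\tau\operatorname{Im}z$. The upper bound in (3.2), and (3.3) with $\tau_1=\tau$, give

$$|u(z)|\le L\log(2+|z|)\qquad(\operatorname{Im}z\ge1),$$

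where $L=C(1+\log^+\Lambda)$ has all moments finite.

**Step 6: rigidity.** The gradient estimate for the harmonic function $u$ gives

$$\big|\tilde F'(z)/\tilde F(z)+i\tau\big|\le CL\,\frac{\log(2+|z|)}{\operatorname{Im}z}\qquad(\operatorname{Im}z\ge2).$$

We have $-\operatorname{Im}(\tilde F'/\tilde F)(x+2i)=\sum_t2/((x-t)^2+4)$, where $t$ runs over the zeros of $\tilde F$. So $[x-1,x+1]$ contains at most $CL\log(2+|x|)$ zeros.

For $x>0$, integrate $\tilde F'/\tilde F+i\tau$ from $2i$ to $x+2i$, and move the path to the other three sides of the square above this segment. This gives

$$\sum_t\int_0^x\frac{2\,ds}{(s-t)^2+4}=\tau x+O\big(L\log^2(2+x)\big).$$

Each integral equals $\pi1_{[0,x]}(t)+O(\langle t\rangle^{-1}+\langle t-x\rangle^{-1})$, and is $O(x/t^2)$ when $|t|>2x+2$. So the number of zeros in $[0,x]$ is $\tau x/\pi+O(L\log^2(2+x))$. The same holds for $[-x,0]$. Thus $(\tau/\pi)^pX$ satisfies (G1), with $CL^2$ in place of $L$. Property (G2) is invariant under dilations.

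**Step 7: small gaps in the bulk.** Let $\kappa\ge0$ be continuous with compact support in $(-R,R)^2$. Apply Lemma 1 to $f(t,Y)=\sum_{y\in Y}\kappa(t,y)$. By Rolle's theorem and (B), $|P_n'(x_j)|\le C_R|x_i-x_j|$ for distinct $x_i,x_j\in[-R,R]$. Using (i) and Fatou's lemma, we get

$$\mathbb E\sum_{x\ne y\in X}\kappa(x,y)|x-y|^{-\beta}\le C_R\sup_y\int\kappa(t,y)\,dt.$$

Choose $\gamma\in(0,1)$ with $\beta+\gamma>1$, and let κ increase to $|x-y|^{-\gamma}$. Then $\sum|x-y|^{-\beta-\gamma}$, taken over distinct points in $(-R,R)$, is integrable. Since $N(R)$ has all moments and $R$ is arbitrary, Hölder's inequality gives (G3). ∎

## 4. Uniqueness of Gibbs states

**Proposition 6.** *Given β and ν, any two Gibbs states have the same law.*

Let $X,Y$ be Gibbs states and let $K\ge1$. We can condition further in (G2) and let $R\to\infty$. This shows that, given all points with labels outside $\{1,\dots,K\}$, the vector $(x_1,\dots,x_K)$ has density proportional to

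$$\prod_{1\le i<j\le K}(x_j-x_i)^\beta\prod_{i=1}^Kx_i^\alpha\prod_{k\notin\{1,\dots,K\}}|1-x_i/x_k|^\beta \tag{4.1}$$

on the set where all points are in increasing order.

### 4.1 The hard edge

We use Holley's inequality in the following form [KR]. If probability densities on $\mathbb R^K$ satisfy $f(x\wedge x')\,g(x\vee x')\ge f(x)g(x')$ for all $x,x'$, then $\int\phi f\le\int\phi g$ for every bounded coordinatewise increasing φ.

The function $(v-u)_+$ is log-supermodular in $(u,v)$. Indeed,

$$(v-u)(v'-u')-(v'-u)(v-u')=(v'-v)(u'-u).$$

The same is true of $(1-u/v)_+$ for $u,v>0$. The density (4.1), including its ordering constraint, is a product of β-th powers of such factors and of functions of one variable. So Holley's inequality shows that it increases stochastically when the outside points increase. Moreover, dilating the outside points dilates the law (4.1).

Take $X$ and $Y$ independent, and let $\varepsilon>0$. By (G1), the event

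$$\{x_k\le(1+\varepsilon)y_k\text{ for all }k>K\}$$

has probability tending to 1 as $K\to\infty$. On this event, the conditional law of $(x_1,\dots,x_K)$ is dominated by that of $(1+\varepsilon)(y_1,\dots,y_K)$. Hence $\mathbb E\phi(X)\le\mathbb E\phi((1+\varepsilon)Y)$ for every bounded continuous increasing function φ of finitely many points. Let $\varepsilon\to0$, and then interchange $X$ and $Y$. The two laws agree.

### 4.2 The bulk: stationarity

This is a Mermin–Wagner argument in the style of Fröhlich and Pfister [FP]. Fix $t\in\mathbb R$. Let χ be smooth, equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. For large $l$ put $\varphi(x)=\chi(l^{-1}\log\langle x\rangle)$. Let

$$\kappa(x,y)=\frac{\varphi(x)-\varphi(y)}{x-y},\qquad\kappa(x,x)=\varphi'(x).$$

For $|y|\le|x|$ we have

$$|\kappa(x,y)|\le\frac Cl\,\frac{\log\langle x\rangle-\log\langle y\rangle}{\langle x\rangle-\langle y\rangle}\le\frac Cl\langle x\rangle^{-3/4}\langle y\rangle^{-1/4},$$

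and $\kappa(x,y)=0$ if $\langle y\rangle>e^{2l}$. By (G1), $N(R)\le CL^2R$ for $R\ge1$. Summing first over $x$ and then over $y$ gives $\sum_{x,y\in X}\kappa(x,y)^2\le CL^4/l$.

For large $l$, the maps $T_\pm=\mathrm{id}\pm t\varphi$ are diffeomorphisms equal to the identity outside a bounded interval. Put

$$D_\pm=\prod_{x\in X}(1\pm t\kappa(x,x))\prod_{x<y\in X}(1\pm t\kappa(x,y))^\beta .$$

Changing variables in (G2) gives $\mathbb E[f(T_\pm X)D_\pm]=\mathbb Ef(X)$ for bounded $f$. In particular $\mathbb ED_\pm=1$. Also $D_+D_-\ge\exp(-Ct^2L^4/l)$. Therefore, as $l\to\infty$,

$$1\ge\tfrac12\mathbb E\big(\sqrt{D_+}+\sqrt{D_-}\big)\ge\mathbb E(D_+D_-)^{1/4}\to1 .$$

So $\mathbb E(1-\sqrt{D_+})^2\to0$, and $D_+\to1$ in $L^1$. If $f$ depends only on a bounded window, then $f(T_+X)=f(X+t)$ for large $l$. Hence $\mathbb Ef(X+t)=\mathbb Ef(X)$. Thus $X$ is stationary, and so is $Y$.

### 4.3 The bulk: coupling the gaps

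As in [EY], we exploit the nonlocal elliptic operator governing the differences $x_i-y_i$. We do so through a static coupling, which works for every β > 0.

**The coupling.** Sample the outside points of $X$ and $Y$ independently. Then, for $i=1,\dots,K$ in turn, sample $x_i$ and $y_i$ from their respective conditional laws given the points already chosen. Do this by applying the two quantile functions to one new uniform random variable. This is the Knothe–Rosenblatt coupling. Put

$$u_i=x_i-y_i,\qquad f_i(X)=\sum_{j\ne i}\frac1{x_i-x_j}.$$

We claim that, conditionally on the outside points,

$$\mathbb E\big[(f_i(X)-f_i(Y))\,u_i\big]\ge0,\qquad1\le i\le K. \tag{4.2}$$

Condition on all points chosen before step $i$. Let $\rho_1,\rho_2$ be the conditional densities of $x_i,y_i$, and let $A_1,A_2$ be their quantile functions, which are bounded.

Since β > 0, the density (4.1), extended by zero, is absolutely continuous in $x_i$ with integrable derivative. So $\rho_1$ is absolutely continuous on ℝ. It is positive on $(x_{i-1},x_{K+1})$ and zero elsewhere. Moreover, $(\rho_1'/\rho_1)(x_i)$ is the conditional expectation of $\beta f_i(X)$ given the first $i$ steps. The same holds for $\rho_2$.

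Let $h_k=\rho_k\circ A_k$ for $k=1,2$. Then $h_k(0)=h_k(1)=0$, $h_k'=(\rho_k'/\rho_k)\circ A_k$ and $A_k'=1/h_k$. Thus β times the conditional expectation of $(f_i(X)-f_i(Y))u_i$ equals

$$\int_0^1(h_1-h_2)'(A_1-A_2)=-\int_0^1(h_1-h_2)\Big(\frac1{h_1}-\frac1{h_2}\Big)\ge0 .$$

This proves (4.2).

**An energy estimate.** Put $b_{ij}=1/((x_i-x_j)(y_i-y_j))>0$. By (G1), the sums defining $f_i$ may be taken symmetrically in the labels, and

$$f_i(X)-f_i(Y)=-\sum_{j\neq i}b_{ij}(u_i-u_j)$$

converges absolutely. Let $\eta_i=K^{-1}\max(0,\min(i,K+1-i))$. Multiply (4.2) by $\eta_i$, sum over $i$, and symmetrize in $i,j$. Averaging over the outside points gives

$$\mathbb E\sum_{i<j}(\eta_i+\eta_j)b_{ij}(u_i-u_j)^2\le\mathbb E\sum_{i<j}|\eta_i-\eta_j|\,b_{ij}\,|u_i^2-u_j^2|. \tag{4.3}$$

We show that the right side is $O(K^{3/8})$. Let $L$ satisfy (G1) for both $X$ and $Y$, and put $M=C_0L^2K^{1/8}$ with $C_0$ large. Only pairs with an index in $[1,K]$ contribute. Call that index $i$, and put $l=|i-j|$.

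If $l\ge M$, then $b_{ij}\le4/l^2$. These pairs contribute at most

$$CL^2K\sum_{l\ge1}\min(l/K,1)(K+l)^{1/4}l^{-2}\le CL^2K^{1/4}\log(2K).$$

If $l<M$, then $|u_i+u_j|\le CM$ and $|\eta_i-\eta_j|\le M/K$. Also

$$b_{ij}|u_i-u_j|\le\delta(x_i)^{-1}+\delta(y_i)^{-1},$$

where δ is the distance to the nearest other point of the same configuration. These pairs contribute at most $CM^3K^{-1}\sum_{i=1}^K(\delta(x_i)^{-1}+\delta(y_i)^{-1})$.

Put $W_k=\sum_{x\in X\cap[k,k+1)}\delta(x)^{-1}$. Since $0\le x_i\le3LK$ for $1\le i\le K$,

$$\sum_{i=1}^K\delta(x_i)^{-1}\le CL^2\sum_{k\ge0}\langle k/K\rangle^{-2}W_k .$$

Stationarity, (G3) and Hölder's inequality give $\sup_k\mathbb E[L^8W_k]\le C$. The same applies to $Y$. So the right side of (4.3) is indeed $O(K^{3/8})$.

Let $\gamma_i=x_{i+1}-x_i$ and $\gamma_i'=y_{i+1}-y_i$, and let $\sum^*$ denote summation over $K/8\le i\le7K/8$. Keeping only $j=i+1$ in (4.3) gives

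$$\mathbb E\sum\nolimits^*\frac{(\gamma_i-\gamma_i')^2}{\gamma_i\gamma_i'}\le CK^{3/8}.$$

By (G1), $\mathbb E\sum^*\gamma_i\gamma_i'\le CK^{5/4}$. The Cauchy–Schwarz inequality yields

$$\mathbb E\sum\nolimits^*|\gamma_i-\gamma_i'|\le CK^{13/16}=o(K). \tag{4.4}$$

**Conclusion.** Fix $l$ and a compactly supported Lipschitz function $h$ on $\mathbb R^{2l+2}$. For $x_i\le t<x_{i+1}$ put $h_X(t)=h(x_{i-l}-t,\dots,x_{i+l+1}-t)$. Then

$$\int_{x_i}^{x_{i+1}}h_X(t)\,dt=\Phi(\gamma_{i-l},\dots,\gamma_{i+l})$$

for a bounded Lipschitz function Φ. By stationarity and (G1),

$$\frac K2\,\mathbb Eh_X(0)=\mathbb E\int_{K/4}^{3K/4}h_X(t)\,dt=\mathbb E\sum_{K/4\le i<3K/4}\Phi(\gamma_{i-l},\dots,\gamma_{i+l})+O(K^{1/8}).$$

The same holds for $Y$. Letting $K\to\infty$ and using (4.4), we get $\mathbb Eh_X(0)=\mathbb Eh_Y(0)$. Since $l$ and $h$ are arbitrary, $X$ and $Y$ have the same law. This proves Proposition 6. ∎

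## 5. Proof of Theorem 1

Take $\xi=0$ and $a=0$. By (T), μ has no atom at 0. So the expectation defining $r_n$, as a function of $r$, increases continuously and strictly from 0 to $n$. Thus $r_n$ is well defined.

We need two consequences of (T). First, since μ is finite, $\mu([-2r,2r])\le C\mu([-r,r])$ for all $r>0$. So for some $d\ge\beta+2$,

$$\sup_{r>0}\int\langle x\rangle^{-d}d\mu_r<\infty. \tag{5.1}$$

Second, let $\mathcal K$ be a compact family of entire functions that does not contain the zero function. Then

$$\inf_{G\in\mathcal K,\ 0<r\le1}\int_{[-1,1]}|G|^\beta d\mu_r>0. \tag{5.2}$$

To see this, take a minimizing sequence along which $G$ and $r$ converge. If $r\to0$, use (T). Otherwise use that 0 is an accumulation point of $\operatorname{supp}\mu$.

**Lemma 7.** *Let $0<r\le1$ and $m=\mu_r$. Suppose that the $n$-point ensemble of $m$ has $\mathbb ES\le1$. Then $|Q(z)|\le Ce^{C|z|}\|Q\|$ for every polynomial $Q$ of degree at most $n$, with $C$ independent of $n$ and $r$.*

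*Proof.* Let $\|Q\|=1$ and fix an integer $k\ge2+d/\beta$. Apply Lemma 1 with $f=(1+|Q|^\beta)\langle x\rangle^{-d}$. By Markov's inequality there is a realization of $P$ with

$$S\le3,\qquad\frac{1+|Q(x_j)|}{|P'(x_j)|}\le C\langle x_j\rangle^{k-1}\quad\text{for all }j.$$

Fix this realization. Lemma 2 gives $1/P=T_0+\mathcal R_0$ and $Q/P=T+\mathcal R$. Both remainders are bounded by $C\langle z\rangle^{k+1}$ on $\operatorname{Im}z\ge1$.

Write $P(z)=Be^{bz}\Pi(z)$, with $B>0$, $b\in\mathbb R$ and

$$\Pi(z)=\prod_j\frac{z-x_j}{\langle x_j\rangle}\,e^{zx_j/\langle x_j\rangle^2}.$$

Then $|\Pi(i)|=1$, and the inequality $1+t\le e^t$ gives $|\Pi(z)|\le e^{S|z|^2/2}$. So Π lies in a fixed compact family of nonzero entire functions with only real zeros. In particular, $|\Pi|$ is bounded above and below on compact subsets of the upper half-plane. By (5.2) and $\|P\|=1$, we have $B\le Ce^{|b|}$.

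We next bound $b$. Take the $k$th finite difference of $1/P$ at the points $z_l=i-(2+l)\operatorname{sgn}b$, $0\le l\le k$. It annihilates $T_0$, so it is bounded by $C$. On the other hand, $|1/P(z_l)|$ is comparable to $B^{-1}e^{(2+l)|b|}$. For large $|b|$ the term $l=k$ dominates, and the difference has modulus at least $ce^{(k+1)|b|}$. Hence $|b|\le C$ and $B\le C$.

Thus $P_*=P/B$ also lies in a fixed compact family of nonzero entire functions with only real zeros. The identity $1/P_*=BT_0+B\mathcal R_0$ shows that $BT_0$ has bounded coefficients. So $|P_*(z)|\ge c\langle z\rangle^{-k-1}$ on $\operatorname{Im}z\ge1$. Lemma 3, with $p=1$, gives $|P_*(z)|\le Ce^{C|z|}$.

Finally, $Q=(BT)P_*+\mathcal RP$. In $\mathcal RP$, bound each $|P(z)/(z-x_j)|$ by its value at $\operatorname{Re}z+i\langle\operatorname{Im}z\rangle$. This gives $|\mathcal RP|\le Ce^{C|z|}$ on all of ℂ. Since $\|Q\|=1$, it follows that

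$$\int_{[-1,1]}|(BT)P_*|^\beta d\mu_r\le C.$$

By (5.2), $BT$ has bounded coefficients. The bound on $Q$ follows. ∎

**The scale tends to zero.** Suppose that $r_n\ge r$ for infinitely many $n$, with $0<r\le1$. Then Lemma 7 gives $|Q(i)|\le C\|Q\|$ for all polynomials $Q$, with $m=\mu_r$. Take $Q=1-(z-i)q$, where the polynomial $q$ approximates $1/(x-i)$ in $L^\beta(\mu_r)$. Then $Q(i)=1$ while $\|Q\|$ is arbitrarily small, a contradiction. So $r_n\to0$.

**Convergence.** Put $m_n=\mu_{r_n}$, so that $X_n=\{x_j/r_n\}$ and $\mathbb ES_n=1$. Hypothesis (A) follows from (T) and (5.1). Hypothesis (B) is Lemma 7. Hypothesis (C) holds with $H_n=1$ and $\tau_0=0$.

By the moment bounds in Proposition 5(i), every subsequential limit $X$ satisfies $\mathbb E\sum_{x\in X}\langle x\rangle^{-2}=1$. In particular, $X$ is nonempty with positive probability. By Propositions 5 and 6, $X$ has the law of $\lambda\Xi_*$, where $\Xi_*$ is the unique Gibbs state and $\lambda>0$ is a constant. The identity $\mathbb E\sum_{x\in\Xi_*}(1+\lambda^2x^2)^{-1}=1$ determines λ. So the whole sequence converges, and Theorem 1 holds with $\Xi_*$ in place of Ξ.

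**Identification.** Apply this result to the Gaussian and Laguerre measures of Section 1, and compare with the limit theorems of [VV] and [RR]. Under either scaling, the distance from 0 to the nearest point has a finite, nonzero limit in law. So the ratio of the two scales stays in a compact subset of $(0,\infty)$. Hence $\Xi_*$ is a dilation of the classical limit. By (G1), it is the dilation chosen in Section 1. Thus $\Xi_*=\Xi$. ∎

## 6. Proof of Theorem 2

Take $\xi=0$ and $V(0)=0$. Put $s=s_n=(n\varrho)^{-p}$. Let $a=V'(0)/\varrho$ in the bulk, and $a=0$ at the hard edge. On $J/s$ define

$$w_n(x)=s^{-\alpha}w(sx),\qquad dm_n(x)=e^{\beta(ax-nV(sx))}w_n(x)\,dx .$$

Then $X_n=\{x_j/s\}$ is the β-ensemble of $e^{-\beta ax}dm_n$.

**Hypothesis (A).** We have $nV(sx)\to ax$ locally uniformly, and $V(x)\ge-C|x|$ on $J$. The assumptions on $w$ give $w_n\,dx\to c\nu$ and $\int_{-R}^Rw_n\le CR^C$ for $R\ge1$. So (A) holds.

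**The potential.** Put

$$g(z)=\int\log|z-t|\,d\sigma(t)-\int\log|t|\,d\sigma(t).$$

We use the following standard facts for a continuous field on an interval [ST, Chapter I]. The support of σ is compact, $g$ is continuous on ℂ, and $g-V$ attains its maximum over $J$ at every point of $\operatorname{supp}\sigma$. Since $0\in\operatorname{supp}\sigma$, we have $g\le V$ on $J$, with equality on $\operatorname{supp}\sigma$.

Let $\tilde\sigma=\sigma$ in the bulk. At the hard edge, let $\tilde\sigma$ be the sum of the images of σ under $x\mapsto\pm\sqrt x$. In both cases the density of $\tilde\sigma$ tends to ϱ at 0, and

$$g((x+iy)^p)=g(x^p)+\frac12\int\log\Big(1+\frac{y^2}{(x-t)^2}\Big)d\tilde\sigma(t).$$

As $x+iy\to0$, the last term is $\pi\varrho|y|(1+o(1))$, while $g(x^p)=V(x^p)$. Together with the logarithmic growth of $g$, this gives, for $\operatorname{Im}z\ge0$,

$$n\,g(sz^p)\to a\operatorname{Re}z+\pi\operatorname{Im}z,\qquad n\,g(sz^p)\le C|z|. \tag{6.1}$$

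**Hypothesis (B), and the bound τ ≤ π.** Let $Q(z)=e^{-az}q(sz)$, with $\deg q\le n$ and $\|Q\|_n=1$. By Remez's inequality, on any compact interval $A$ we have $|q|\ge e^{-\varepsilon n}\max_A|q|$ on a subset of measure at least $c(\varepsilon)|A|$. Since $w>0$ a.e., the integral of $w$ over such a subset of a fixed $A\subset J$ is bounded below.

Cover $\operatorname{supp}\sigma$ by finitely many intervals on which $V$ oscillates by at most ε. Since ε is arbitrary, we get $\log|q|\le nV+\varepsilon_nn$ on $\operatorname{supp}\sigma$, where $\varepsilon_n\downarrow0$ does not depend on $q$. By the maximum principle, $\log|q|\le ng+\varepsilon_nn$ on ℂ.

The function $v(z)=\log|q(sz^p)|-ng(sz^p)$ is therefore subharmonic and at most $\varepsilon_nn$ in the upper half-plane. For a small fixed $\delta>0$, the normalization of $Q$ gives $\int_{|t|\le\delta n}e^{\beta v}\omega\,dt\le C$. The rest of the real line has harmonic measure at most $C|z|/n$ at $z$. By Lemma 4,

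$$v(z)\le C\log(2+|z|)+C\varepsilon_n|z|\qquad(\operatorname{Im}z\ge1).$$

With (6.1) and vertical monotonicity, this proves (B). It also shows that every limit $F$ of $P_n$ satisfies

$$|F((iy)^p)|\le Cy^Ce^{\pi y}\qquad(y\ge1). \tag{6.2}$$

**Hypothesis (C).** We perturb σ so that its potential lies strictly below $V$ away from 0, and then discretize it.

Let $\chi\not\equiv0$ be a smooth even real function supported close to 0, and put $\psi=(\chi*\chi)''$. Then $\int\psi=0$. On the real line, the potential $\Psi(z)=\int\log|z-t|\psi(t)\,dt$ equals

$$\Psi(x)=\frac12\int|k|\,\hat\chi(k)^2\cos(kx)\,dk .$$

So $\Psi|_{\mathbb R}$ is smooth, has a strict positive global maximum at 0, and tends to 0 at infinity.

For small $\varepsilon>0$, the measure $\tilde\sigma+\varepsilon\psi\,dt$ is positive. It corresponds, as above, to a probability measure $\sigma_\varepsilon$ on $J$. The potential of $\sigma_\varepsilon$, normalized to vanish at 0, is given by $g_\varepsilon(z^p)=g(z^p)+\varepsilon(\Psi(z)-\Psi(0))$. It satisfies (6.1) with π replaced by

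$$\tau_\varepsilon=\pi(1+\varepsilon\psi(0)/\varrho).$$

We claim that for large $n$,

$$n\,g_\varepsilon(x+is)\le nV(x)+C\qquad(x\in J). \tag{6.3}$$

Near 0, the bound $\sigma_\varepsilon'(y)\le C|y|^{1/p-1}$ gives

$$g_\varepsilon(x+is)-g_\varepsilon(x)=\frac12\int\log\Big(1+\frac{s^2}{(x-y)^2}\Big)d\sigma_\varepsilon(y)\le Cs^{1/p}\le \frac{C'}n,$$

and $g_\varepsilon\le V$. Away from 0, we have $g_\varepsilon\le V-c$, and $g_\varepsilon$ is uniformly continuous. This proves (6.3).

Choose $y_j$ with $\sigma_\varepsilon((-\infty,y_j])=(j-\frac12)/n$, and put $q_n(x)=\prod_{j=1}^n(x-y_j)$. The function

$$D(y)=\#\{j:y_j\le y\}-n\sigma_\varepsilon((-\infty,y])$$

satisfies $|D|\le1$ and has compact support in $J$. Integration by parts gives

$$\log|q_n(s\zeta)|-n\,g_\varepsilon(s\zeta)=\text{const}+\operatorname{Re}\int D(su)\Big(\frac1{\zeta-u}-\frac1{i-u}\Big)du .$$

Hence, for suitable constants $c_n>0$,

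$$\big|\log|c_nq_n(s\zeta)|-n\,g_\varepsilon(s\zeta)\big|\le C\log(2+|\zeta|)\qquad\text{if }\operatorname{dist}(\zeta,\operatorname{supp}\nu)\ge1. \tag{6.4}$$

Put $H_n(\zeta)=c_ne^{-a\zeta}q_n(s\zeta)$. Since $|H_n(x)|\le|H_n(x+i)|$, the estimates (6.3) and (6.4) give $|H_n|^\beta dm_n\le C\langle x\rangle^Cw_n\,dx$. This is the integrability required in (C).

By (6.4) and vertical monotonicity, the functions $H_n$ are locally uniformly bounded. By (6.4), any subsequential limit $H$ satisfies the lower bound in (C) with $\tau_0=\tau_\varepsilon$. It has infinitely many zeros, because $H_n$ has at least $cR^{1/p}-1$ zeros in $[0,R]$ for large $n$.

**Conclusion.** Let $(F,X)$ be a subsequential limit of $(P_n,X_n)$. For each small ε, pass to a further subsequence along which $H_n$ converges. Proposition 5 shows that $(\tau/\pi)^pX$ is a Gibbs state and that $\tau\ge\tau_\varepsilon$. By (3.1), τ does not depend on ε, so $\tau\ge\pi$. By (6.2), $\tau\le\pi$. Thus $X$ is the unique Gibbs state, which is Ξ by Section 5. ∎
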